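\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\def\AA{{\mathbb A}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cO{{\mathcal O}}
\def\ee{{\mathbf e}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Multiplicities of fibers of del Pezzo fibrations]
{Multiplicities of fibers of del Pezzo fibrations: optimal bounds for canonical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inequality for holomorphic Lefschetz numbers on threefolds with a canonical cyclic quotient. We deduce that every component of a fiber of a weak del Pezzo fibration with canonical singularities has multiplicity at most $9$. This bound is optimal, and we determine, for each degree of the general fiber, exactly which multiplicities occur.
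\end{abstract}

\maketitle

\section{Introduction}

\subsection*{}
We work over $\CC$. Let $f\colon X\to C$ be a Fano fibration over a smooth curve, and write the fiber over $o\in C$ as
\[
f^*(o)=\sum_i m_iP_i,
\]
with distinct prime divisors $P_i$. The conjecture of M\textsuperscript{c}Kernan and Shokurov, proved by Birkar \cite{Bir}, implies that the $m_i$ are bounded in terms of $\dim X$ and a positive lower bound for the log discrepancies of $X$. The problem we consider is to find the optimal bound. For canonical singularities and relative dimension one, it is $2$ (see \cite{HJL}). In relative dimension two, Mori and Prokhorov \cite{MP} proved that $\gcd_i(m_i)\leq 6$ when $X$ is terminal.

We solve the problem in relative dimension two, for canonical singularities and for the individual multiplicities $m_i$. The values that occur are
\[
1,\ 2,\ 3,\ 4,\ 5,\ 6,\ 8,\ 9.
\]

The proof starts by using the Minimal Model Program to isolate one component, of multiplicity $m$, and by passing to a cyclic cover of degree $m$. We then apply the holomorphic Lefschetz formula to the difference of the sheaves $\cO(D)$ and $\cO(D+K)$. The main point is that for $D=0$, canonicity forces all local terms to have the same argument. Their sum is known, and this bounds the Lefschetz number for every $D$. No classification of canonical singularities is needed.

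\subsection{}\label{sec:setup}
Here is the setting for the inequality. Let $m\geq 2$. Let $p\colon W\to T$ be a projective surjective morphism with connected fibers, from a terminal threefold to a smooth affine curve. Suppose that $\mu_m$ acts on $W$ and $T$, compatibly with $p$, and write $g_\zeta$ for the automorphism given by $\zeta\in\mu_m$. We assume the following:
\begin{enumerate}
\item[(a)] There is $t\in\cO(T)$ with exactly one zero, which is simple, such that $g_\zeta^*t=\zeta t$ for all $\zeta$.
\item[(b)] The action on $W$ is free in codimension one, and $W/\mu_m$ has canonical singularities.
\item[(c)] The divisor $-K_W$ is $p$-nef and $p$-big.
\end{enumerate}
Let $W_0$ be the fiber defined by $t$, and let $F$ be a general fiber. We fix a nonzero invariant rational $3$-form $\omega$ on $W$ and take $K_W=\dv(\omega)$.

If $D$ is an invariant Weil divisor on $W$, then $\mu_m$ acts on the subsheaf $\cO_W(D)$ of $\CC(W)$. We put
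\[
\tau_D(\zeta)=\sum_i(-1)^i\tr\big(g_\zeta^*\mid H^i(W_0,\cO_W(D)\otimes\cO_{W_0})\big),
\qquad
\sigma_D=\tau_D-\tau_{D+K_W}.
\]
These are virtual characters of $\mu_m$.

\begin{thm}\label{thm:trace}
For every invariant $\QQ$-Cartier Weil divisor $D$ on $W$, we have $\sigma_D(1)=-K_F\cdot D|_F$ and
\begin{equation}\label{eq:trace}
|\sigma_D(\zeta)|\leq|1-\zeta|\quad\text{for all }\zeta\in\mu_m\smallsetminus\{1\}.
\end{equation}
\end{thm}

\begin{remark}
One can think of $\sigma_D$ as the equivariant Euler characteristic of $D$ on an anticanonical curve in $W_0$. The theorem does not assume that such a curve exists.
\end{remark}

\subsection{}
We turn to multiplicities.

\begin{defn}
A \emph{canonical weak del Pezzo fibration} is a projective surjective morphism $f\colon X\to C$ with connected fibers, from a threefold with canonical singularities to a smooth curve, such that $-K_X$ is $f$-nef and $f$-big. Its \emph{degree} is $d=K_F^2\in\{1,\ldots,9\}$, where $F$ is a general fiber.
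\end{defn}

\begin{thm}[Multiplicities of fibers]\label{thm:main}
Let $m\geq 1$ and $1\leq d\leq 9$ be integers. There is a canonical weak del Pezzo fibration of degree $d$ with a fiber component of multiplicity $m$ if and only if one of the following holds:
\begin{enumerate}
\item[(i)] $m\leq 6$;
\item[(ii)] $m=8$ and $d\in\{2,4,6,8\}$;
\item[(iii)] $m=9$ and $d\in\{3,6,9\}$.
\end{enumerate}
The list is unchanged if one requires $-K_X$ to be $f$-ample, or if one instead requires $X$ to be terminal.
\end{thm}

The bound carries over to bases of any dimension.

\begin{cor}\label{cor:base}
Let $f\colon X\to Z$ be a projective surjective morphism of normal varieties, with connected fibers and $\dim X-\dim Z=2$. Suppose that $X$ is canonical and that $-K_X$ is $f$-nef and $f$-big. Over each codimension one point of $Z$, every component of the fiber has multiplicity in $\{1,\ldots,6,8,9\}$.
\end{cor}

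\subsection{Remarks on earlier work}
The closest result is that of Mori and Prokhorov \cite{MP}, which rests on Reid's Riemann--Roch formula for terminal threefolds. They need $-K_X$ to be nef and big only near a general fiber, so Theorem~\ref{thm:main} does not contain their theorem. It does show that their bound $6$ fails both for canonical singularities and for single components of fibers on terminal threefolds.

Reid's formula, itself derived from the Lefschetz formula in \cite{Reid}, does not apply to arbitrary Weil divisors on canonical threefolds. Kawakita \cite{Kwk} and Jiang and Liu \cite{JL} get around this, in other problems, by comparing Euler characteristics on a crepant terminal model. We also use such a model, but we estimate the fixed point contributions one group element at a time. The link between inequalities for fractional parts and signs of trigonometric products, which we use in Lemma~\ref{lem:sign}, is familiar from the work of Beukers and Heckman \cite{BH}.

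G.~Chen and Zhou \cite{CZ} reduced Shokurov's conjecture to the boundedness of fiber multiplicities. Optimal forms of that conjecture in relative dimension one are due to Han, Jiang and Luo \cite{HJL} and to B.~Chen \cite{Ch1}. For toric fibrations, see \cite{AB,BC,Ch2}. Our examples are blow-ups and blow-downs of toric ones. The singularities $\frac19(1,4,7)$ and $\frac18(1,5,6)$ that appear in them belong to the classification of canonical cyclic quotients in \cite{II}.

Shokurov's conjecture also bounds from below the log canonical threshold of $f^*(o)$. Our examples show that in our setting no bound better than $1/9$ is possible. We do not prove that the threshold is always at least $1/9$.

\section{Proof of Theorem \ref{thm:trace}}

\subsection{The Lefschetz formula}\label{sec:lef}
We write $\ee(a)=\exp(2\pi ia)$. Eigenvalues of an automorphism always refer to its action by pull-back.

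Let $\gamma$ be an automorphism of finite order of a projective scheme $N$, with finitely many fixed points, and let $L$ be a line bundle linearized for the group $\langle\gamma\rangle$. The theorem of Baum, Fulton and Quart \cite{BFQ} states that
\begin{equation}\label{eq:BFQ}
\sum_i(-1)^i\tr\big(\gamma^*\mid H^i(N,L)\big)=\sum_{\gamma(x)=x}\epsilon_x(L)\,h_x.
\end{equation}
Here $\epsilon_x(L)$ is the root of unity by which $\gamma$ acts on the fiber of $L$ at $x$. The number $h_x$ depends only on the action on $\widehat\cO_{N,x}$. If the germ $(N,x)$ is equivariantly embedded in a smooth germ $M$, whose fixed locus $M^\gamma$ has conormal space $\mathcal N$ at $x$, then
\begin{equation}\label{eq:local}
h_x=\frac{\sum_j(-1)^j\tr\big(\gamma^*\mid\Tor_j^{\cO_M}(\cO_N,\cO_{M^\gamma})_x\big)}{\det(1-\gamma^*\mid\mathcal N)}.
\end{equation}

We will also use the following facts about singularities.
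\begin{enumerate}
\item[(S1)] A finite cover, \'etale in codimension one, of a canonical (respectively, terminal) variety is canonical (respectively, terminal); see \cite[Proposition~5.20]{KM}.
\item[(S2)] A terminal threefold with Cartier canonical divisor has isolated hypersurface singularities \cite[Corollary~5.38]{KM}. Every $\QQ$-Cartier Weil divisor on it is Cartier \cite[Lemma~5.1]{Kaw}.
\item[(S3)] Let a finite cyclic group act linearly on $\CC^3$, freely in codimension one. The quotient is canonical if and only if $a_1+a_2+a_3\geq 1$ for each nontrivial element, where its eigenvalues are $\ee(a_i)$ with $0\leq a_i<1$. This is the Reid--Tai criterion \cite[(4.11)]{Reid}.
\item[(S4)] Let $\gamma$ act diagonally on $\CC^4$ with eigenvalues $\ee(a_i)$, where the $a_i$ are positive rational numbers. Let $\phi$ be an eigenfunction defining a normal hypersurface germ $V$ on which $\langle\gamma\rangle$ acts freely in codimension one. If $V/\langle\gamma\rangle$ is canonical, then $\sum_ia_i-\operatorname{wt}(\phi)\geq 1$. Here $\operatorname{wt}(\phi)$ is the least weight of a monomial of $\phi$, for the weights $a_i$; see \cite[(4.6)]{Reid}.
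\end{enumerate}

\subsection{}
We need one remark and one lemma on the local behavior at fixed points.

\begin{remark}\label{rem:curve}
Let $\gamma\neq 1$ be an automorphism of finite order of a smooth threefold germ, such that $\langle\gamma\rangle$ acts freely in codimension one with canonical quotient. If $\gamma$ fixes a curve pointwise, then its eigenvalues are $1,\lambda,\lambda^{-1}$, with $\lambda\neq1$. Indeed, they are $1,\ee(a),\ee(b)$ with $0<a,b<1$. Applying (S3) to $\gamma$ and $\gamma^{-1}$ gives $a+b\geq1$ and $2-a-b\geq 1$.
\end{remark}

\begin{lem}\label{lem:sign}
Let $(V,x)$ be a terminal Gorenstein threefold germ, and let $\gamma$ be an automorphism of finite order having $x$ as an isolated fixed point. Suppose that $\langle\gamma\rangle$ acts freely in codimension one, with canonical quotient. Let $t\neq 0$ be a function with $\gamma^*t=\zeta t$, where $\zeta\neq1$, and let $h_x$ be the local term \eqref{eq:local} of the divisor $(t=0)$. If $\kappa$ is the eigenvalue of $\gamma$ on the fiber of $\omega_V$ at $x$, then
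\[
\frac{(1-\kappa)\,h_x}{1-\zeta}
\]
is a non-negative real number.
\end{lem}

\begin{proof}
Embed $V$ equivariantly as a hypersurface $(\phi=0)$ in $(\CC^4,0)$, with
\[
\gamma^*x_i=\ee(a_i)x_i,\qquad\gamma^*\phi=\ee(b)\phi,\qquad a_i,b\in(0,1].
\]
If $V$ is smooth, we take $\phi=x_1$ and $a_1=b=1$. Put $\alpha=\sum_ia_i-b$. The residue of $dx_1\wedge\dots\wedge dx_4/\phi$ generates $\omega_V$, so $\kappa=\ee(\alpha)$.

Every monomial of $\phi$ has positive weight congruent to $b$ modulo $\ZZ$, hence $\operatorname{wt}(\phi)\geq b$. By (S4), or by (S3) if $V$ is smooth, we obtain
\begin{equation}\label{eq:age}
\alpha\geq1.
\end{equation}

Lift $t$ to an eigenfunction on $(\CC^4,0)$. We compute \eqref{eq:local} with the Koszul complex of the regular sequence $\phi,t$. Since the fixed subspace of $\CC^4$ meets $V$ only at the origin, it has dimension at most one.

\smallskip
\noindent{\bf Case 1}. All $a_i$ are less than $1$. Then
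\[
h_x=(1-\zeta)\,\frac{1-\ee(b)}{\prod_{i=1}^4(1-\ee(a_i))}.
\]
This vanishes if $b=1$, so we may assume that $b<1$.

\smallskip
\noindent{\bf Case 2}. We have $a_1=1$, say, and $a_2,a_3,a_4<1$. The restriction of $\phi$ to the $x_1$-axis is nonzero, which forces $b=1$. Let $\ell$ be its order of vanishing. The restriction of $t$ to this axis is zero, because $\zeta\neq 1$. Therefore
\[
h_x=(1-\zeta)\,\frac{\ell}{\prod_{i=2}^4(1-\ee(a_i))}.
\]

In both cases, replacing $\gamma$ by $\gamma^{-1}$ changes $\alpha$ to $3-\alpha$. Thus \eqref{eq:age} gives $1\leq\alpha\leq2$. The identity
\[
1-\ee(a)=2\sin(\pi a)\exp\big(\pi i(a-\tfrac12)\big)
\]
shows, again in both cases, that
\[
\frac{h_x}{1-\zeta}=\rho\exp\big(-\pi i(\alpha-\tfrac32)\big)\quad\text{for some }\rho>0.
\]
Multiplying by $1-\ee(\alpha)$ gives $-2\rho\sin(\pi\alpha)$, which is non-negative for $1\leq\alpha\leq 2$.
\end{proof}

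\begin{proof}[Proof of Theorem \ref{thm:trace}]
The sheaves $\cO_W(D)$ and $\cO_W(D+K_W)$ are torsion-free, hence flat over $T$. The fiber $F$ is smooth and avoids the finitely many singular points of $W$. Riemann--Roch on $F$ gives
\[
\sigma_D(1)=\chi(F,D|_F)-\chi(F,D|_F+K_F)=-K_F\cdot D|_F.
\]

From now on we fix $\zeta\neq1$ and write $g=g_\zeta$. By (c) and Kawamata--Viehweg vanishing, $Rp_*\cO_W=\cO_T$. Since $W$ is Cohen--Macaulay, duality gives an equivariant isomorphism $Rp_*\omega_W\simeq\omega_T[-2]$. At the zero of $t$, the sheaf $\omega_T$ is generated by $dt$. Base change to this point gives $\tau_0(\zeta)=1$ and $\tau_{K_W}(\zeta)=\zeta$. Hence
\begin{equation}\label{eq:total}
\sigma_0(\zeta)=1-\zeta.
\end{equation}

We next construct a cover of $W$ on which only isolated fixed points will matter. By (a) and (b), the fixed locus of $g$ lies in $W_0$ and has dimension at most one. By the base point free theorem, there is $r\geq2$ such that $-rK_{W/\mu_m}$ is Cartier and globally generated. Let $B$ be the pull-back to $W$ of a general member of this linear system. By Bertini's theorem, $B$ is smooth, avoids the singular points of $W$ and the isolated fixed points of $g$, and is transversal to the fixed curves of $g$. It is non-empty by (c).

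We have $B+rK_W=\dv(\psi)$ for an invariant rational function $\psi$. Let $\pi\colon V\to W$ be the normalization of $W$ in the field $\CC(W)(y)$, where $y^r=\psi$, and write $\pi^*B=rR$. The threefold $V$ is smooth along $R$. Away from $R$, the map $\pi$ is \'etale in codimension one. As $\dv(y)=\pi^*K_W+R$, the form
\[
\theta=\pi^*\omega/y
\]
generates $\omega_V$ on $V\smallsetminus R$. By (S1), $V$ is terminal and Gorenstein. By (S2), $L=\cO_V(\pi^*D)$ is a line bundle. Moreover,
\begin{equation}\label{eq:push}
\pi_*L=\bigoplus_{l=0}^{r-1}\cO_W(D+lK_W)\cdot y^l.
\end{equation}

For $\eta\in\mu_r$, let $\gamma_\eta$ be the lift of $g$ to $V$ with $\gamma_\eta^*y=\eta y$. Note that $\gamma_\eta^*\theta=\eta^{-1}\theta$. On $V\smallsetminus R$, the group $\langle\gamma_\eta\rangle$ acts freely in codimension one with canonical quotient, by (b) and (S1). Let $\Lambda(\eta)$ be the left side of \eqref{eq:BFQ} for $\gamma_\eta$ and $L$ on the projective scheme $V_0=(t=0)\subset V$. By \eqref{eq:push},
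\[
\Lambda(\eta)=\sum_{l=0}^{r-1}\eta^l\,\tau_{D+lK_W}(\zeta).
\]
Fourier inversion on $\mu_r$ yields
\begin{equation}\label{eq:inversion}
\sigma_D(\zeta)=\frac1r\sum_{\eta\neq1}(1-\eta^{-1})\Lambda(\eta),
\end{equation}
the term $\eta=1$ having dropped out.

We claim that $\gamma_\eta$ has finitely many fixed points when $\eta\neq 1$. Those on $R$ lie over the finitely many fixed points of $g$ on $B$. Suppose that $\gamma_\eta$ fixes a curve pointwise. At a general point of this curve, $V$ is smooth and $\theta$ generates $\omega_V$. Remark~\ref{rem:curve} then gives $\eta^{-1}=1$, which proves the claim. We may thus substitute \eqref{eq:BFQ} into \eqref{eq:inversion}. There are two kinds of terms.

Let first $x\notin R$ be a fixed point of $\gamma_\eta$. Lemma~\ref{lem:sign} applies with $\kappa=\eta^{-1}$. It shows that the pair $(\eta,x)$ contributes $(1-\zeta)\,c\,\epsilon_x(L)$ to \eqref{eq:inversion}, where $c\geq0$ is independent of $D$.

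Next let $z\in B$ be fixed by $g$, and let $x$ be the unique point over $z$; it is fixed by every $\gamma_\eta$. By the choice of $B$ and Remark~\ref{rem:curve}, there are coordinates $z_1,z_2,z_3$ at $z$, with eigenvalues $1,\lambda,\lambda^{-1}$, such that $B=(z_1=0)$. The function $\omega/(dz_1\wedge dz_2\wedge dz_3)$ is a $g$-invariant local equation of $K_W$. Dividing $y$ by it gives a local equation $u$ of $R$ with $\gamma_\eta^*u=\eta u$. In the coordinates $u,z_2,z_3$ at $x$, we find for $\eta\neq1$ that
\[
h_x=\frac{1-\zeta}{(1-\eta)\,|1-\lambda|^2}.
\]
Since $D$ is Cartier at $z$, the number $\epsilon_x(L)$ is the eigenvalue of $g$ on the fiber of $\cO_W(D)$ at $z$, and so does not depend on $\eta$. We also have
\[
\sum_{\eta\neq1}\frac{1-\eta^{-1}}{1-\eta}=-\sum_{\eta\neq1}\eta^{-1}=1.
\]
The total contribution of $x$ to \eqref{eq:inversion} is therefore $(1-\zeta)\,\epsilon_x(L)/(r|1-\lambda|^2)$.

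Collecting the terms, we obtain a finite sum
\[
\sigma_D(\zeta)=(1-\zeta)\sum_jc_j\,\epsilon_j(D).
\]
The $c_j$ are non-negative and independent of $D$, the $\epsilon_j(D)$ are roots of unity, and $\epsilon_j(0)=1$. Taking $D=0$ and comparing with \eqref{eq:total} gives $\sum_jc_j=1$. The triangle inequality now proves \eqref{eq:trace}.
\end{proof}

\subsection{}
The integrality of virtual characters turns Theorem~\ref{thm:trace} into a bound on $m$.

\begin{cor}\label{cor:num}
In the setting of \S\ref{sec:setup}, let $e<m$ be a positive divisor of $m$. Suppose that some invariant $\QQ$-Cartier Weil divisor $D$ satisfies $-K_F\cdot D|_F\equiv e\pmod m$. Then either $m\leq6$, or $(m,e)$ is one of $(8,2)$, $(8,4)$, $(9,3)$.
\end{cor}

\begin{proof}
Subtracting from $\sigma_D$ a multiple of the regular character, we get a virtual character
\[
\sigma(\zeta)=\sum_{k=0}^{m-1}n_k\zeta^k,\qquad n_k\in\ZZ,
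\]
with $\sigma(1)=e$ and $|\sigma(\zeta)|\leq|1-\zeta|$ for $\zeta\neq1$. Put $N=\sum_kn_k^2$. Since $\sum_kn_k=e$, we have $N\geq e$ and $N\equiv e\pmod2$. Parseval's identity, together with $\sum_\zeta|1-\zeta|^2=2m$, gives
\begin{equation}\label{eq:parseval}
e\leq N\leq2+\frac{e^2}{m}.
\end{equation}
As $e\leq m/2$, it follows that $e\leq4$. If $e=4$, then \eqref{eq:parseval} gives $m\leq 8$, and if $e=3$, it gives $m\leq9$.

For the other two cases, let $\zeta=\ee(1/m)$. If $e=1$, then $N=1$. Hence $1=|\sigma(\zeta)|\leq2\sin(\pi/m)$, and so $m\leq6$.

If $e=2$, then $N=2$, so $\sigma$ is a sum of two characters, say with exponents $a$ and $b$. Put $w=\zeta^{a-b}$. The inequalities at $\zeta$ and $\zeta^2$ read $|1+w|\leq|1-\zeta|$ and $|1+w^2|\leq|1-\zeta^2|$, that is,
\[
\operatorname{Re}w\leq-\cos(2\pi/m)\quad\text{and}\quad|\operatorname{Re}w|\leq\sin(2\pi/m).
\]
Thus $\cos(2\pi/m)\leq\sin(2\pi/m)$, and so $m\leq8$. Since $e$ divides $m$, the four cases give the stated list.
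\end{proof}

\section{Del Pezzo fibrations and multiplicities}

\subsection{}
Let $f\colon X\to C$ be a canonical weak del Pezzo fibration of degree $d$, and let $P$ be a component of $f^*(o)$ of multiplicity $m\geq2$. We freely replace $C$ by an affine neighborhood of $o$. The next two propositions bring us to the setting of \S\ref{sec:setup}.

We use two results of \cite{BCHM}. A canonical variety has a projective crepant $\QQ$-factorial terminal model (Corollary~1.4.3). For a $\QQ$-factorial klt pair whose boundary is big over the base, the relative MMP with scaling terminates (Corollary~1.4.2).

\begin{prop}\label{prop:irreducible}
Without changing $d$ and $m$, we may assume that $f^*(o)=mP$ and that $f$ is smooth over $C\smallsetminus\{o\}$.
\end{prop}

\begin{proof}
Replace $X$ by a crepant $\QQ$-factorial terminal model. The general fiber is then smooth, and we shrink $C$ so that $f$ is smooth away from $o$. For a sufficiently divisible $r\geq 2$, the system $|-rK_X|$ is free. Let $\Delta$ be $1/r$ times a general member. Then $(X,\Delta)$ is klt, all its exceptional discrepancies are non-negative, and $K_X+\Delta\sim_\QQ0$. Furthermore, $\Delta$ is big over $C$ and contains no component of $f^*(o)$.

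Let $Q$ be the sum of the components of $f^*(o)$ other than $P$. For small rational $\varepsilon>0$, run an MMP with scaling over $C$ for
\[
K_X+\Delta+\varepsilon Q\sim_\QQ\varepsilon Q.
\]
Every contracted curve lies in the transform of $Q$. Hence $P$ is not contracted, and nothing changes away from $o$. At the end, the transform of $Q$ is nef over $C$. It is effective and supported on a proper subset of a connected fiber, so it is zero, by Zariski's lemma on a general hyperplane section. The fiber over $o$ is now $mP$.

Keeping the same notation, run an MMP with scaling over $C$ for
\[
K_X+(1+\varepsilon)\Delta\sim_\QQ\varepsilon\Delta\sim_\QQ-\varepsilon K_X.
\]
Since $\Delta$ is nef on the other fibers, every contracted curve lies in $\Delta\cap P$. All steps are therefore flips in the fiber over $o$. At the end, $-K_X$ is nef and big over $C$.

All steps of both programs are crepant for $(X,\Delta)$. An exceptional divisor over the final model is either exceptional over the terminal model we started from, or a component of $Q$. In both cases its discrepancy for the pair is non-negative. The final model is $\QQ$-factorial and $\Delta\geq0$, so that model is canonical.
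\end{proof}

\begin{prop}\label{prop:cover}
In the situation of Proposition~\ref{prop:irreducible}, there is a $\mu_m$-equivariant morphism $p\colon W\to T$ satisfying the assumptions of \S\ref{sec:setup}, with $T/\mu_m=C$, whose generic fiber is the base change of that of $f$. Moreover, every invariant Weil divisor on $W$ is $\QQ$-Cartier.
\end{prop}

\begin{proof}
We may assume that $o=\dv(s)$ for some $s\in\cO(C)$. Let $T$ be the curve $t^m=s$, and let $X'$ be the normalization of $X\times_CT$. Since $\dv(f^*s)=mP$, the $\mu_m$-cover $X'\to X$ is \'etale in codimension one. By (S1), $X'$ is canonical.

Take an equivariant resolution of $X'$ and run the equivariant MMP over $X'$ (see \cite[\S2.2]{KM}). This produces a terminal threefold $W$, on which invariant Weil divisors are $\QQ$-Cartier, with $K_W$ nef over $X'$. By the negativity lemma, $W\to X'$ is crepant. In particular, it is an isomorphism over the smooth locus of $X'$, and $K_W$ is the pull-back of $K_X$. This gives (a), (c) and the assertion on the generic fiber.

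Let $h\colon Y=W/\mu_m\to X$ be the induced birational morphism. The ramification formula gives $K_Y+\Delta_Y=h^*K_X$, where $\Delta_Y\geq0$ has as its support the branch divisor of $W\to Y$. Since $X$ is canonical, $K_Y-h^*K_X\geq0$. Hence $\Delta_Y=0$ and $h$ is crepant, which gives (b).
\end{proof}

\subsection{}
We now prove the upper bounds.

\begin{proof}[Proof of the ``only if'' part of Theorem \ref{thm:main}]
We may assume that $m\geq2$. Take $W$ as in Proposition~\ref{prop:cover}, and put $e=\gcd(m,d)$.

If $e<m$, choose $l$ with $ld\equiv e\pmod m$ and apply Corollary~\ref{cor:num} to $D=-lK_W$. We find that $m\leq6$, or $m=8$ and $2\mid d$, or $m=9$ and $3\mid d$.

If $e=m$, then $m$ divides $d\leq9$. The only possibility outside the list is $m=d=7$. In that case, the geometric generic fiber of $f$ is obtained from $\PP^2$ by two blow-ups. Its Picard group has the standard basis $H,E_1,E_2$, with $-K=3H-E_1-E_2$.

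Suppose that a class $E=aH-b_1E_1-b_2E_2$ satisfies $E^2=K\cdot E=-1$. Then $b_1+b_2=3a-1$ and $b_1^2+b_2^2=a^2+1$. This gives $(3a-1)^2\leq2(a^2+1)$, so $a\in\{0,1\}$. The only such classes are therefore
\[
E_1,\quad E_2,\quad H-E_1-E_2.
\]
Their sum is $H$, which is thus Galois invariant. The Brauer group of $\CC(C)$ is trivial by Tsen's theorem, so $H$ is the class of a divisor on the generic fiber of $f$.

Pull back five times this divisor to the generic fiber of $p$, and let $D$ be its closure in $W$. Then $D$ is invariant and $-K_F\cdot D|_F=15\equiv1\pmod7$. This contradicts Corollary~\ref{cor:num}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:base}]
Let $G$ be a prime divisor on $Z$. Shrinking $Z$ around the generic point of $G$, we may assume that $Z$ is smooth and affine. Let $C\subseteq Z$ be an intersection of $\dim Z-1$ general hyperplane sections; it meets $G$ transversally at general points. By Bertini's theorem and adjunction, $f^{-1}(C)\to C$ is a canonical weak del Pezzo fibration. Each component of $f^*G$ that dominates $G$ restricts to a non-empty reduced divisor on $f^{-1}(C)$, and distinct components have no common component after restriction. The multiplicities are thus preserved, and Theorem~\ref{thm:main} applies.
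\end{proof}

\subsection{Optimality of the bounds}
It remains to realize every pair $(d,m)$ in Theorem~\ref{thm:main}. Products give $m=1$, so let $m\geq2$ and $\zeta=\ee(1/m)$.

Let $S$ be a smooth weak del Pezzo surface, with an automorphism $g$ of order $m$. Let $g$ act on $\AA^1$ by $g^*t=\zeta t$, and consider the morphism
\[
X_S=(S\times\AA^1)/\langle g\rangle\longrightarrow\AA^1
\]
given by $t^m$. The action is free in codimension one. Hence $-K_{X_S}$ is relatively nef and big, the general fiber is $S$, and the fiber over $0$ is irreducible of multiplicity $m$. We call $(S,g)$ \emph{admissible} if $X_S$ is canonical.

A point of $S$ has \emph{type} $(a,b)_k$ if its stabilizer has order $k$ and $g^{m/k}$ acts on its cotangent space with eigenvalues $\ee(a/k),\ee(b/k)$. The corresponding point of $X_S$ is the quotient singularity $\frac1k(a,b,1)$. By (S3), it is canonical whenever $a\equiv-1$ or $a+b+1\equiv0\pmod k$.

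\begin{lem}\label{lem:operations}
Admissibility is preserved by
\begin{enumerate}
\item blowing up an orbit of points of type $(-1,b)_k$, provided that the result is a weak del Pezzo surface;
\item contracting a $g$-invariant $(-1)$-curve.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), each point of an exceptional curve has type $(-1,b+1)_k$, or $(-1-b,b)_k$, or $(-1,0)_{k'}$ with $k'\mid k$. All of these give canonical points. In (2), the induced morphism $h\colon X_S\to X_{S'}$ satisfies $K_{X_S}-h^*K_{X_{S'}}\geq0$, so discrepancies do not decrease.
\end{proof}

\begin{proof}[Proof of the remaining assertions of Theorem \ref{thm:main}]
Consider the following weighted projective planes $\PP$. In each, $\Gamma$ is a smooth anticanonical curve contained in the smooth locus, and $g$ acts on $(x_0,x_1,x_2)$ with eigenvalues $(1,\zeta^a,\zeta^b)$.
\[
\begin{array}{c|c|c|c|c}
\PP&\Gamma\colon\ x_0^n+x_1^{n_1}+x_2^{n_2}&m&(a,b)&s\\ \hline
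\PP^2&x_0^3+x_1^3+x_2^3&9&(4,7)&3\\
\PP(1,1,2)&x_0^4+x_1^4+x_2^2&8&(5,6)&2\\
\PP(1,2,3)&x_0^6+x_1^3+x_2^2&2,\ldots,6&(2,3)&1
\end{array}
\]
The minimal resolution $S$ of $\PP$ is a weak del Pezzo surface of degree $sn$.

We first check that $(S,g)$ is admissible. In each row,
\[
a+b+1\equiv n_1a\equiv n_2b\pmod m.
\]
The forms $dx_1\wedge dx_2\wedge dt/x_i^{n_i}$, for $i=1,2$, written in the chart $x_0=1$, are therefore invariant. They have no zeros on $S\times\AA^1$, and their only common poles lie over $[1:0:0]$. Away from this point, $X_S$ is klt with Cartier canonical divisor, hence canonical.

At $[1:0:0]$ we apply (S3) to the sums $\{ka/m\}+\{kb/m\}+k/m$, for $0<k<m$. In the first two rows, these are
\[
\tfrac43,\tfrac53,1,\tfrac43,\tfrac53,2,\tfrac43,\tfrac53
\qquad\text{and}\qquad
\tfrac32,1,\tfrac32,1,\tfrac32,2,\tfrac32.
\]
In the third row the sum is $6v-\lfloor2v\rfloor-\lfloor3v\rfloor$ with $v=k/m$, which is at least $1$ for $1/6\leq v<1$. Thus $(S,g)$ is admissible.

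We next lower the degree. The automorphism $g^s$ of $\PP$ coincides with the one that multiplies $x_0$ by $\zeta^{-s}$ and fixes $x_1$ and $x_2$. The $s$ points of $\Gamma\cap(x_0=0)$ form one orbit, of type $(-1,0)_{m/s}$. The curve $\Gamma'=(x_1^{n_1}+x_2^{n_2}=0)$ is $g$-invariant. At each of the $s$ points there are eigencoordinates $u,w$ for $g^s$, with $w$ invariant, in which
\[
\Gamma'=(w=0)\quad\text{and}\quad\Gamma=(w=u^n).
\]
Blow up this orbit, then the orbit above it on the strict transform of $\Gamma'$, and so on, $j$ times in all, where $0\leq j<n$. The $i$th center has type $(-1,i-1)_{m/s}$ and lies on the strict transform of $\Gamma$.

On the resulting surface, the strict transform of $\Gamma$ is an irreducible anticanonical curve of self-intersection $s(n-j)>0$. The surface is thus a weak del Pezzo surface of this degree, and it is admissible by Lemma~\ref{lem:operations}(1). We obtain the degrees $9,6,3$ for $m=9$, the degrees $8,6,4,2$ for $m=8$, and the degrees $6,5,\ldots,1$ for $m\leq6$.

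In the third row, $S$ is a toric weak del Pezzo surface of degree $6$, and $g$ belongs to the torus. Three contractions of $(-1)$-curves lead from $S$ to $\PP^2$, and these curves are torus invariant. Lemma~\ref{lem:operations}(2) gives the degrees $7,8,9$ for $m\leq6$.

Finally, replacing $S$ by its anticanonical model is crepant and makes the anticanonical divisor relatively ample. Replacing $X_S$ by a crepant terminal model makes the total space terminal. Both operations preserve the degree and keep a fiber component of multiplicity $m$.
\end{proof}

\end{document}
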